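# An approximation scheme for Euclidean Steiner network with unbounded requirements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic approximation scheme for the Steiner network problem in the Euclidean plane. The input consists of $n$ terminals and an arbitrary edge-connectivity requirement for every pair of them. For every fixed $\epsilon>0$, the scheme finds a network within a factor $1+\epsilon$ of the shortest, in time $n^{O((\log\log n)^4)}$ times a polynomial in the input size. It runs in polynomial time whenever the requirements are at most $n^{1/(\log\log n)^4}$. Steiner forest is the case in which all requirements are 0 or 1.

## 1 Introduction

### 1.1 Result and background

An instance of the *Steiner network* problem, also called survivable network design, consists of $n$ terminals and an integer requirement $r(u,v)\ge 0$ for every two of them. A solution is a multigraph containing $r(u,v)$ edge-disjoint $u$–$v$ paths for every pair. We study the version in which the terminals are points of the Euclidean plane. A solution may use additional vertices (*Steiner points*) and any number of copies of a segment. Its cost is its total length, with every copy paid for. Let $R$ be the largest requirement. We prove:

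**Theorem 1.1.** *For every fixed $\epsilon>0$ there is a deterministic $(1+\epsilon)$-approximation algorithm for the Steiner network problem in the Euclidean plane. Its running time is a polynomial in the input size times*
$$\min\{2R,\,n\}^{O((\log\log n)^4)}.$$

This is a polynomial-time approximation scheme (PTAS) for all $R\le n^{1/(\log\log n)^4}$. For unrestricted requirements, given in binary, it falls short of a PTAS by the $(\log\log n)^4$ in the exponent. It still shows that the unrestricted problem is not APX-hard, unless all of NP can be solved in time $n^{O((\log\log n)^4)}$.

The methods of Arora [3] and Mitchell [18] give PTASes for Euclidean Steiner tree. Borradaile, Klein and Mathieu [7] extended Arora's method to Steiner forest, the case $R=1$. Steiner forest was later given PTASes in planar graphs [5] and in doubling metrics [4, 9].

For higher connectivity, the published schemes that we know of restrict both the size and the form of the requirements. Czumaj and Lingas [10] treat a uniform constant requirement. Czumaj, Lingas and Zhao [11] treat requirements of the form $r(u,v)=\min\{r_u,r_v\}$ with constant values $r_v$. In planar graphs, requirements of this form have been handled for values up to two [6] and three [8]. For arbitrary requirements, the best ratio that we know of, even in the plane, comes from Jain's 2-approximation for graphs [15].

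### 1.2 Recursive dissection

Arora encloses the instance in a randomly shifted square and quarters it recursively. He shows that some near-optimal solution crosses each side of each square only a few times, at designated points called *portals*. A dynamic program can then list the possible crossings.

Crossings are removed by buying a stretch of the dissection line. With requirement $R$, that stretch must be bought $R$ times, and about $R/\epsilon$ crossings per side survive. Listing them one by one takes time exponential in $R$.

We instead gather crossings into bundles, always moving a smaller bundle to a nearby larger one. A crossing belongs to the smaller bundle only $O(\log R)$ times. As a result, $O(\epsilon^{-1}\log 2R)$ bundles per side suffice.

### 1.3 Small dynamic programming table

The table for a square must record two further things.

The first is how well its portals are connected, inside and outside the square. The exact answer is a minimum-cut value for every subset of the portals. In a planar network these values are determined by the intervals of portals [16], whose values form a Monge matrix. Storing that matrix exactly is still too expensive. We round it *up* to a member of a short list, and buy enough copies of the square's boundary to make the rounded values true. The encoding uses second differences, as does the compression of planar metrics in [1].

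The second is how each terminal depends on the portals. We use the *cells* of [7]: terminals that are close together and must both reach the outside are required to be connected to each other. Applying this idea separately to each order of magnitude of the requirements would make the number of cells grow with $R$. A counting argument on the Gomory–Hu tree shows that a constant number of cells serves all magnitudes at once.

**Basic notation and definitions.** A *network* is a finite multigraph whose vertices are located at points of the plane. We write $d_H(X)$ for the number of edges of $H$ with exactly one end in $X$, and $\lambda_H(u,v)$ for the least value of $d_H(X)$ over sets $X$ separating $u$ from $v$. We often use
$$\lambda_H(u,w)\ge\min\{\lambda_H(u,v),\lambda_H(v,w)\}.\tag{1}$$
By (1), it suffices to keep the positive requirements on a maximum spanning forest of $r$. We call these at most $n-1$ pairs *demands*. Let $D$ be the largest distance between the ends of a demand, and let $\rho(X)$ be the largest requirement separated by $X$.

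OPT is the optimal length, which is attained by Lemma 2.3. Logarithms are base 2. We assume $\epsilon\le1/4$ and prove a ratio of $1+O(\epsilon)$. Constants hidden in length bounds are absolute, while those in running times may depend on $\epsilon$. We ignore the rounding of square roots.

We use the following published results.

- **Splitting off** (Mader [17]; see [12]). Suppose $v$ has positive even degree and meets no bridge. Then some two edges $vx,vy$ can be replaced by $xy$, or deleted if $x=y$, without changing $\lambda$ between vertices other than $v$.
- **Uncrossing** (Jain [15]). In a feasible multigraph, call $X$ *tight* if $d(X)=\rho(X)$. There is a laminar family of tight sets whose cuts, as incidence vectors, span the cuts of all tight sets.
- **Rounding** (Jain [15]). Suppose a multigraph becomes feasible when further edges are added with fractional multiplicities $x_e\in[0,1]$. Then it becomes feasible by adding a subset of those edges that costs at most twice the cost of $x$.
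- **Gomory–Hu tree** [14]. There is a weighted tree on the vertices of $H$ in which $\lambda_H(u,v)$ is the least weight on the $u$–$v$ path. The weight of each tree edge equals $d_H$ of either side of that edge.

## 2 The algorithm

The algorithm first makes the requirements polynomially bounded (Section 2.1). It then partitions and discretizes the instance (Sections 2.2 and 2.3). For every shift of the dissection (Section 2.4), it designates possible portals and a few representative terminals in each square (Sections 2.5 and 2.6), and runs the dynamic program of Section 3. It returns the shortest network found.

### 2.1 Reduce the requirements

Let $\kappa=\lceil n^3/\epsilon^2\rceil$.

**Lemma 2.1.** *(a) If every demand has requirement at least $\kappa$, a $(1+\epsilon)$-approximation can be found in polynomial time.*

*(b) Suppose that, for some integer $b\ge1$, every demand is either low (at most $b$) or high (at least $b\kappa$). Then the optima for the low and the high demands alone satisfy $\mathrm{OPT}_{\rm low}+\mathrm{OPT}_{\rm high}\le(1+O(\epsilon))\mathrm{OPT}$.*

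*Proof.* (a) Double an optimal network, split off all its Steiner points, and halve the result (compare [13]). This gives a fractional solution of length at most OPT that uses only segments between terminals.

Find the best such solution by linear programming. Round its fewer than $n^2$ multiplicities down, and add $n^2$ copies of the segment of each demand. The result is feasible. The added length is at most $n^3D$, while $\mathrm{OPT}\ge\kappa D$.

(b) Let $G$ be optimal. For each high demand $(s,t)$, take the closed axis-parallel square centered at $s$ with half-side $n|st|/\epsilon$. Let $\Omega$ be the union of these squares, and subdivide $G$ at their boundaries.

Fix $r(s,t)$ edge-disjoint paths for a high demand $(s,t)$. At most $\epsilon\,\mathrm{OPT}/(n|st|)$ of them leave its square. Replace each of those by a copy of the segment $st$. Summing over the demands gives
$$\mathrm{OPT}_{\rm high}\le\operatorname{length}(G\cap\Omega)+\epsilon\,\mathrm{OPT}.$$

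For the low demands, take the part of $G$ outside $\Omega$. For each square, add $b$ copies of its boundary and $b$ copies of a shortest segment from each terminal inside it to that boundary. Subdivide at all intersections.

Two overlapping squares either have intersecting boundaries or both contain the center of one of them. So the additions are $b$-edge-connected within each component of $\Omega$. They also contain all terminals of the component and all points where $G$ enters it. Hence the low demands are met.

The square of $(s,t)$ costs $O(bn^2|st|/\epsilon)$, and $\mathrm{OPT}\ge b\kappa|st|$. All squares together therefore cost $O(\epsilon)\mathrm{OPT}$. ∎

**Lemma 2.2.** *At the loss of a factor $1+O(\epsilon)$ and polynomial time, we may assume $R\le\kappa^{\lceil1/\epsilon\rceil}$.*

*Proof.* For $a=1,\dots,\lceil1/\epsilon\rceil$, let *band* $a$ consist of the demands with requirement in $[\kappa^a,\kappa^{a+1})$. Apply Lemma 2.1(b) repeatedly to the even bands, and then to the odd bands. This shows that the optima of the bands sum to at most $2(1+O(\epsilon))^{\lceil1/\epsilon\rceil}\mathrm{OPT}=O(\mathrm{OPT})$. So some band has optimum $O(\epsilon)\mathrm{OPT}$.

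Try every band. Solve separately the demands below it, in it and above it, using Lemma 2.1(a) for the last two. By Lemma 2.1(b), the three optima for the cheapest band sum to $(1+O(\epsilon))\mathrm{OPT}$. ∎

### 2.2 Partition

We have $D\le\mathrm{OPT}<nRD$. Group the terminals by joining any two that are at distance at most $nRD$. Each demand lies within a group, and no component of an optimal network meets two groups. The groups are therefore independent instances. We repeat this inside each group until none splits, and treat the groups separately. We may thus assume that the terminals have diameter at most $n^2RD$.

### 2.3 Discretize

To round Steiner points we need a bound on their number.

**Lemma 2.3.** *For every feasible network there is one that is no longer and has at most $2nR$ edges. In particular, by compactness, some optimal network has at most $2nR$ edges.*

*Proof.* Among the feasible networks that are no longer than the given one, take one with the fewest edges and no isolated Steiner point. Every edge leaves a tight set. By uncrossing, there is a laminar family $\mathcal L$ of tight sets with $\rho>0$ such that every edge leaves a member of $\mathcal L$. Each member contains a terminal, so the members have at most $2n$ distinct intersections with the terminal set. It suffices to show that no two members have the same intersection.

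Otherwise, let $X\subsetneq X'$ be two such members with no member between them, and let $k=d(X)=d(X')$. No member of $\mathcal L$ splits $X'\setminus X$, so no edge has both ends in that set.

Take a vertex $v\in X'\setminus X$. It is a Steiner point, with $a$ edges to $X$ and $a'$ edges leaving $X'$. From $d(X\cup\{v\})\ge k$ and $d(X'\setminus\{v\})\ge k$ we get $a=a'$.

If $a=1$, replace the two edges by one. If $a\ge2$, then $k\ge2$. The $k$ edge-disjoint paths of a pair attaining $\rho(X)$ use all edges leaving $X$ or $X'$, so no edge at $v$ is a bridge. We can then split off at $v$. In both cases we lose an edge and gain no length, a contradiction. ∎

Round the terminals to a grid of spacing $\epsilon D/(nR)$. Terminals that coincide are merged, keeping the largest requirements. Joining each original terminal to its rounded position by $R$ edges costs at most $\epsilon D$.

For the analysis, take an optimal network from Lemma 2.3, project it into the bounding box of the terminals, and round its vertices too. This gives a feasible network $G$ for the rounded instance with
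$$\operatorname{length}(G)\le(1+3\epsilon)\mathrm{OPT}.$$
It has at most $2nR$ edges, and its vertices lie on an $N\times N$ piece of the grid, where $N=O(n^3R^2/\epsilon)$.

Let $P$, $B$ and $\Gamma$ be the smallest powers of two with
$$P\ge\epsilon^{-1}\log 2R,\qquad B\ge\epsilon^{-3},\qquad \Gamma\ge(nR)^5N^2P.$$
Scale so that the grid spacing is $\Gamma$. Then $\Gamma\le\epsilon\,\mathrm{OPT}$. Translate so that the grid points are centers of integer unit squares and lie in $(0,L/2)^2$, where $L=O(N\Gamma)$ is a power of two. From now on, a *line* is a horizontal or vertical line with integer coordinate.

### 2.4 Dissect

For a *shift* $(a,b)\in\{0,\dots,L/2-1\}^2$, the root square is $[-a,L-a]\times[-b,L-b]$. Each square is divided into four children, down to the unit squares, which are the *leaves*.

The algorithm tries all shifts, but we analyze a uniformly random one. Let $\ell$ be a line meeting $(0,L/2)^2$. For $1\le 2^i\le L/2$,
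$$\Pr[\ell\text{ bounds squares of side }2^i]=2^{-i}.\tag{2}$$
This event is independent of the component of the shift parallel to $\ell$.

### 2.5 Designate portals

Let $A$ be the smallest power of two that is at least $\epsilon^{-1}\log L$. Note that $A\ge P$. Divide each side of a non-root square $Q$ into $P$ equal half-open *slots*. Divide it also into $A$ equal pieces, whose midpoints are called *sites*.

The *corner portal* of $Q$ is the corner that it shares with its parent. A *portal set* of $Q$ consists of the corner portal and at most one site from each slot. It has at most $4P+1$ points, ordered cyclically along $\partial Q$.

### 2.6 Designate representatives

The *cells* of a square $Q$ of side $2^i$ are the dissection squares of side $\max\{1,2^i/B\}$ inside it. For a line $\ell$ and a terminal $t$, let $r_\ell(t)$ be the largest requirement between $t$ and a terminal on the other side of $\ell$, or 0 if there is none.

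We strengthen the requirements as follows. For every square $Q$, every line $\ell$ bounding $Q$, and every two terminals $t,t'$ in a common cell of $Q$, we require connectivity at least
$$\min\{r_\ell(t),r_\ell(t')\}.\tag{3}$$
Let $\bar r$ be the closure of the original and new requirements under rule (1), with $\bar r(t,t)=\infty$.

**Lemma 2.4.** *In polynomial time we can choose, for every square $Q$, a set $W(Q)$ of at most $4B^2$ terminals of $Q$, called its representatives, such that:*

1. *if $Q$ is not a leaf, every representative of $Q$ is a representative of a child;*
2. *if $t\in Q$, $v\notin Q$ and $r(t,v)>0$, then $\bar r(t,w)\ge r(t,v)$ for some $w\in W(Q)$.*

*Proof.* A leaf is represented by its terminal, if it has one. Let $Q$ be a non-leaf square. For each cell $C$ and each line $\ell$ bounding $Q$, let $t^*$ maximize $r_\ell$ in $C$. If $r_\ell(t^*)>0$, the child containing $t^*$ has a representative $w$ with $\bar r(t^*,w)\ge r_\ell(t^*)$. Put $w$ in $W(Q)$.

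If $t\in C$ and $v\notin Q$, some bounding line $\ell$ separates them. Then $r(t,v)\le r_\ell(t)\le r_\ell(t^*)$, and (3) gives $\bar r(t,t^*)\ge r_\ell(t)$. Hence $\bar r(t,w)\ge r(t,v)$. ∎

The root has no representatives.

**Lemma 2.5.** *Suppose $\lambda_H(w,w')\ge\bar r(w,w')$ whenever $w$ and $w'$ represent two different children of the same square. Then $H$ meets the requirements $r$.*

*Proof.* By property 1 and induction, the same inequality holds for two representatives of the same square.

We next claim that every $w$ as in property 2 satisfies $\lambda_H(t,w)\ge r(t,v)$. At a leaf, $w=t$. Otherwise let $w'$ be given by property 2 for the child containing $t$. By induction, $\lambda_H(t,w')\ge r(t,v)$. Both $w$ and $w'$ represent children of $Q$, so $\lambda_H(w',w)\ge\bar r(w',w)\ge r(t,v)$. The claim follows from (1).

Finally, consider a demand $(u,v)$ and the smallest square containing both ends. Property 2 gives representatives $w_u,w_v$ of the two children involved. They satisfy $\bar r(w_u,w_v)\ge r(u,v)$. Apply (1) to $u,w_u,w_v,v$. ∎

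## 3 The dynamic program

### 3.1 The dynamic programming algorithm

#### Summaries of cut functions

Let $Z$ be a portal set, and let $Z^+$ be either $Z$ or $Z$ together with one further element $w$. A *disc graph* on $Z$ is a multigraph containing $Z^+$, drawn without crossings in a closed disc, with $Z$ on the boundary in its cyclic order. Its *cut function* is
$$h(Y)=\min\{d(X):X\cap Z^+=Y\}\qquad(Y\subseteq Z^+).$$
Let $\operatorname{cyc}(Y)$ be the number of edges of the cycle through $Z$ that have exactly one end in $Y$.

**Lemma 3.1.** *In time $2^{O(P\log^4P)}$ we can construct a list $\mathcal N(Z^+)$ of functions with the following property. Suppose that in a disc graph on $Z$ every vertex of $Z$ has degree at most $2R$, and the degrees of all but at most five of them sum to at most $\Lambda$. Then some $\hat h\in\mathcal N(Z^+)$ satisfies*
$$h\le\hat h\le h+\mu\cdot\operatorname{cyc},\qquad\text{where }\mu=\lfloor\Lambda/(P\log P)\rfloor.$$

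We prove this in Section 3.4. We evaluate a function on $Z^+$ at an arbitrary set $X$ of points by evaluating it at $X\cap Z^+$.

#### Indices of the table: configurations

A *configuration* of a non-root square $Q$ consists of:

- a portal set $Z$;
- an *inside summary* $f\in\mathcal N(Z)$ and an *outside summary* $g\in\mathcal N(Z)$;
- a summary $f^w\in\mathcal N(Z\cup\{w\})$ for each $w\in W(Q)$.

The root has a single configuration, with $Z=\emptyset$ and $f=g=0$.

#### Local networks

Each square buys a *local network* $F$.

- A leaf buys at most one of two things: up to $R$ copies of a segment between two portals, or $R$ copies of the star from its center to all its portals. It may also buy up to $5R$ copies of its boundary.
- A non-leaf $Q$ has children $Q_1,\dots,Q_4$. For each portal of a child that lies on $\partial Q$, it may buy a segment to one portal of $Q$, with multiplicity a power of two that is at most $2R$. It may also buy up to $5R$ copies of each of $\partial Q,\partial Q_1,\dots,\partial Q_4$.

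Boundaries are subdivided at all corners and portals of $Q$ and its children that lie on them.

#### Consistent configurations

Write $f_j,f_j^w,g_j$ for the summaries of child $Q_j$. The configurations of $Q$ and its children are *consistent* with $F$ if the following hold for every set $X$ of points.

- **Inside.** $f(X)\le d_F(X)+\sum_i f_i(X)$.
- **Representative.** For each $w\in W(Q)$, with $w\in Q_j$,
$$f^w(X)\le d_F(X)+f_j^w(X)+\textstyle\sum_{i\ne j}f_i(X).$$
- **Outside.** For each $j$,
$$g_j(X)\le d_F(X)+g(X)+\textstyle\sum_{i\ne j}f_i(X).$$
- **Demand.** If $j\ne k$ and $X$ separates $w\in W(Q_j)$ from $w'\in W(Q_k)$, then
$$\bar r(w,w')\le d_F(X)+g(X)+f_j^w(X)+f_k^{w'}(X)+\textstyle\sum_{i\ne j,k}f_i(X).$$

For a leaf, the conditions are just $f(X)\le d_F(X)$ and $f^w(X)\le d_F(X)$.

A *labeling* gives every square a configuration and a local network so that all these conditions hold. Its length is the total length of its local networks.

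**Theorem 3.2 (Structure Theorem).** *In expectation over the shift, the shortest labeling has length at most $(1+O(\epsilon))\mathrm{OPT}$.*

#### Dynamic programming procedure

We fill tables from the leaves up. For a configuration $\pi$ of $Q$, let
$$\mathrm{DP}_Q[\pi]=\min\Big\{\operatorname{length}(F)+\sum_j\mathrm{DP}_{Q_j}[\pi_j]\Big\},$$
where the minimum is over all consistent choices of $F$ and child configurations $\pi_j$. The sum is empty at a leaf.

**Theorem 3.3.** *The entry of the root is the length of a shortest labeling. The union of the local networks of any labeling meets the requirements $r$.*

### 3.2 Running time

A square has at most $(A+1)^{4P}\,2^{O(B^2P\log^4P)}$ configurations. Given the portal sets, there are $2^{O(P\log P)}$ local networks, since $\log R=O(P)$. The consistency conditions depend only on how $X$ meets a set of $O(P+B^2)$ points, so they can be checked exhaustively.

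There are $O(L^2)$ squares and $O(L^2)$ shifts. The total time is therefore
$$L^{O(1)}\,2^{O(P\log A+B^2P\log^4P)}.\tag{4}$$

### 3.3 Correctness (proof of Theorem 3.3)

The first statement holds because each condition involves only a square and its children.

For the second, let $H$ be the union of the local networks, with multiplicities added and coincident vertices identified. Let $H_Q$ consist of the edges bought by $Q$ and its descendants. Fix a set $X$ of points.

The inside and representative conditions give, by induction from the leaves,
$$d_{H_Q}(X)\ge f(X)\quad\text{and}\quad d_{H_Q}(X)\ge f^w(X).$$
The outside condition then gives $d_{H-H_Q}(X)\ge g(X)$, by induction from the root.

The edges of $H$ are partitioned into $F$, $H-H_Q$ and the four sets $H_{Q_i}$. So the right side of the demand condition is at most $d_H(X)$. Lemma 2.5 now applies. ∎

### 3.4 Few summaries suffice (proof of Lemma 3.1)

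Let $Z=\{z_1,\dots,z_k\}$. We may assume $\Lambda\le2kR$. The function $h$ is invariant under complementation and submodular. It satisfies $h(Y\triangle Y')\le h(Y)+h(Y')$. Adding $z_i$ to a set changes $h$ by at most $\deg z_i$.

For $0\le a\le b\le k-1$, call the set $\{z_{a+1},\dots,z_b\}$ *elementary*, and likewise its union with $\{w\}$ if $w$ is present. We first encode approximate values on the elementary sets. We then extend them to all sets.

#### Encoding the elementary values

Treat the sets with $w$ and the sets without $w$ separately. For either kind, let $\Phi(a,b)$ be the value of $h$. The value $\Phi_0=\Phi(a,a)$ does not depend on $a$ and is at most $2kR$. For $1\le i<j\le k-1$, put
$$\gamma(i,j)=\Phi(i-1,j-1)+\Phi(i,j)-\Phi(i,j-1)-\Phi(i-1,j).$$
Put $\gamma(i,j)=0$ for other indices, and let $\sigma_i=\Phi(i-1,i)-\Phi_0$. Submodularity gives $\gamma\ge0$. Induction on $b-a$ gives
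$$\Phi(a,b)=\Phi_0+\sum_{a<i\le b}\sigma_i-\sum_{i>a,\ j\le b}\gamma(i,j).\tag{5}$$

We have $|\sigma_i|\le\deg z_i$. Each of the sums $\sum_j\gamma(i,j)$ and $\sum_j\gamma(j,i)$ telescopes to a difference of two marginal values of $z_i$, so each is at most $2\deg z_i$.

Call the at most five exceptional indices *heavy*. Store them, together with the exact values of $\mu$, of $\Phi_0$, of the heavy $\sigma_i$, and of the $\gamma(i,j)$ with both indices heavy. This takes $O(\log PR)=O(P)$ bits.

Let $\sigma'$ and $\gamma'$ be the remaining terms. Then $\sum|\sigma'_i|\le\Lambda$ and $\sum\gamma'(i,j)\le4\Lambda$. Let $q=\lceil\log k\rceil+1$ and $\tau=1+\lfloor\mu/(q+1)\rfloor$. Then
$$(q+1)(\tau-1)\le\mu,\qquad\Lambda/\tau=O(P\log^2P).$$
We store two kinds of rounded data.

- Each prefix sum of $\sigma'$ is rounded down to a multiple of $\tau$. This takes $O(P\log P)$ bits.
- For each dyadic interval $I\subseteq\{1,\dots,2^{q-1}\}$, we store the nondecreasing function
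$$b\mapsto\Big\lfloor\tau^{-1}\sum_{i\in I,\ j\le b}\gamma'(i,j)\Big\rfloor$$
by listing its unit steps. Each index lies in $q$ dyadic intervals, so there are at most $4q\Lambda/\tau=O(P\log^3P)$ steps in all. Each is named by $O(\log P)$ bits.

The whole encoding has $O(P\log^4P)$ bits.

All the quantities are integers, so each rounding loses at most $\tau-1$. The range $i>a$ is a disjoint union of at most $q$ dyadic intervals. Evaluating (5) from the stored data therefore errs by at most $(q+1)(\tau-1)\le\mu$.

For $a<b$, add $\mu$ to this estimate. For $a=b$, use the exact value $\Phi_0$. Since $\operatorname{cyc}(E)=2$ when $a<b$, we obtain values $\hat\Phi(E)$ with
$$h(E)\le\hat\Phi(E)\le h(E)+\mu\operatorname{cyc}(E)\quad\text{for every elementary }E.\tag{6}$$

#### Extending to all sets

For $Y\not\ni z_k$, let $\hat h(Y)$ be the minimum of $\sum_t\hat\Phi(E_t)$ over all ways of writing $Y$ as a symmetric difference of elementary sets $E_t$. Extend $\hat h$ to the other sets by complementation.

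The list $\mathcal N(Z^+)$ consists of the functions obtained in this way from all encodings with nonnegative $\hat\Phi$. Each is computed by a shortest-path calculation on $2^{O(P)}$ sets.

The bound $\hat h\ge h$ follows from (6) and the inequality for symmetric differences.

For the upper bound we use the decomposition into elementary cuts, as in [16]. Add edges of weight zero to the disc graph: the boundary cycle through $Z$, and enough non-crossing edges to make the graph connected.

Let $X\not\ni z_k$ attain $h(Y)$. Its cut is a disjoint union of minimal cuts. Let $X_t$ be the side of the $t$-th minimal cut that avoids $z_k$. Then $X$ is the symmetric difference of the $X_t$.

Both sides of a minimal cut are connected, so by planarity they do not alternate along the boundary. Hence $E_t=X_t\cap Z^+$ is elementary. By (6) and the disjointness of the cuts,
$$\hat h(Y)\le\sum_t\big(d(X_t)+\mu\operatorname{cyc}(E_t)\big)=h(Y)+\mu\operatorname{cyc}(Y).\qquad∎$$

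## 4 Proof of the Structure Theorem (Theorem 3.2)

We start from the network $G$ of Section 2.3. We turn it into a plane graph $G^*$ that uses few portals (Section 4.1) and meets the strengthened requirements $\bar r$ (Section 4.2). Rounding the cut functions of $G^*$ then gives a labeling (Section 4.3).

We first create some slack. Adding a $3\epsilon$ fraction of a second copy of each edge multiplies every cut of $G$ by at least $(1+\epsilon)^2$. By Jain's rounding theorem, doubling some edges of $G$ gives a network $G'$ with $\operatorname{length}(G')\le(1+6\epsilon)\operatorname{length}(G)$ and
$$\lambda_{G'}(u,v)\ge\lfloor(1+\epsilon)^2\lambda_G(u,v)\rfloor\quad\text{for all terminals }u,v.\tag{7}$$
Neither $G$ nor $G'$ depends on the shift.

Let $M_\ell$ be the number of edges of $G'$ that cross the line $\ell$. An edge of length $s\ge1$ crosses at most $4s$ lines, so
$$\sum_\ell M_\ell=O(\mathrm{OPT}).\tag{8}$$

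Subdivide the edges of $G'$ at all vertices that they pass through. This leaves $O((nR)^2)$ distinct segments, no two of which overlap. Translate $G'$ by a tiny generic vector, so that no edge passes through a corner of a leaf. Call a leaf *busy* if it contains a vertex or meets two distinct segments.

The vertices lie on an $N\times N$ grid of spacing $\Gamma$. So two segments that are not parallel form an angle of $\Omega(1/N^2)$, and they share $O(N^2)$ leaves. Segments on distinct parallel lines are at distance at least $\Gamma/(\sqrt2N)>\sqrt2$, and they share none. Collinear segments share only leaves that contain a vertex. Hence there are $O((nR)^4N^2)$ busy leaves. Buying $R$ copies of a star in each of them costs
$$O((nR)^4N^2RP)=O(\Gamma)=O(\epsilon)\mathrm{OPT}.\tag{9}$$

### 4.1 Few portals

Fix a line $\ell$ and the component of the shift parallel to it. This determines the dyadic intervals of $\ell$ aligned with the dissection. We consider those with lengths from $1/P$ to $L/2$.

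For such an interval $I$, let $c(I)$ be the number of edges of $G'$ crossing it, and let $m(I)=\min\{R,c(I)\}$.

Every interval with $c(I)>0$ has an *anchor*. For a shortest interval, the anchor is any crossing point in it. A longer interval inherits the anchor of the half with the larger $c$, ties being broken by position. The other half is its *light half*. Let $\omega(I)$ be the value of $m$ on the light half, with $\omega(I)=0$ if $c(I)=0$.

**Lemma 4.1.** $\sum_I\omega(I)\le(2+\log R)M_\ell$.

*Proof.* If the light half of $I$ has fewer than $R$ crossings, charge one unit to each of them. Each charge at least doubles the number of crossings in the interval containing the charged crossing. So a crossing is charged at most $1+\log R$ times.

Otherwise $\omega(I)=R$, and $I$ is a branching node in the forest of intervals with $c\ge R$. That forest has at most $M_\ell/R$ leaves. ∎

For a slot $I$ of $Q$ with $c(I)>0$, let $z_I$ be the site whose piece contains the anchor of $I$. These points and the corner portal form the portal set $Z(Q)$. Two equal squares with a common side have the same portals in the slots of that side.

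#### The graph $G^*$

We define a disc graph $G^*_Q$ on $Z(Q)$, from the leaves up. Every vertex has a *location*, which determines edge lengths. Distinct vertices may have the same location.

In a busy leaf, the center is joined to each $z_I$ by $m(I)$ edges and to the corner portal by $R$ edges. The center is the leaf's terminal, if it has one. If a non-busy leaf is crossed by a segment, its two portals $z_I,z_{I'}$ are joined by $m(I)=m(I')$ edges. Other leaves have no edges.

For a non-leaf $Q$, we proceed in four steps.

1. Place the graphs of the children side by side, and identify their common portals. Their remaining portals lie on $\partial Q$ and include its four corners.
2. For each remaining portal $z$, create a vertex $z'$ with the same location. Join $z$ to $z'$ by $m(I)$ edges if $z=z_I$, and by $R$ edges if $z$ is a corner.
3. Join the vertices $z'$ by a cycle that surrounds the children. This is the *ring* of $Q$. Its multiplicity is zero for now.
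4. Unless $Q$ is the root, create the portals of $Q$ outside the ring. If $z=z_{I'}$ and $I'$ is a half of the slot $I$ of $Q$, join $z'$ to $z_I$ by $m(I')$ edges, called *links*. Join the corner portal of $Q$ by $R$ edges to the ring vertex with the same location.

The edges added in steps 2–4 form the *frame* of $Q$. They respect the cyclic order, so the drawing has no crossings. Let $G^*$ be the graph of the root.

Both $G^*_Q$ and the rest $G^*-G^*_Q$ are disc graphs on $Z(Q)$, the latter when viewed on the sphere. In each of them,
$$\deg z_I\le2m(I),\quad\text{and the corner portal has degree at most }R.\tag{10}$$
This holds whatever the multiplicities of the rings, since no ring passes through a portal vertex.

**Lemma 4.2.** *For all terminals $u,v$, we have $\lambda_{G^*}(u,v)\ge\min\{R,\lambda_{G'}(u,v)\}$.*

*Proof.* First perform the construction with $c(I)$ in place of $m(I)$. Each crossing of a line by an edge of $G'$ then has its own route. The route starts at the portal of the leaf on one side and climbs through the slots containing the crossing point. It reaches the common portal of two sibling squares and descends on the other side. Inside a busy leaf, all routes meet at the center.

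So edge-disjoint paths of $G'$ become edge-disjoint walks. Capping all multiplicities at $R$ preserves $\min\{R,\lambda\}$. ∎

#### The increase in length is small

In a non-busy leaf, each end of the segment moves by at most $1/P$. By (8), the edges in these leaves have total length at most $\operatorname{length}(G')+O(\epsilon)\mathrm{OPT}$. Busy leaves are covered by (9).

Consider a slot $I$ of a square of side $2^i\ge2$. The links from its light half have length at most $2^i/P$. The links from the other half have length at most $2^i/A$, because that half has the same anchor as $I$. By (2) and Lemma 4.1, the expected length of the links on the two sides of $\ell$ is at most
$$2\sum_{i}2^{-i}\sum_{|I|=2^i/P}\Big(\omega(I)\frac{2^i}{P}+c(I)\frac{2^i}{A}\Big)\le2M_\ell\Big(\frac{2+\log R}{P}+\frac{\log L}{A}\Big)=O(\epsilon)M_\ell.\tag{11}$$
Apart from the rings, all other edges have length zero.

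### 4.2 The cell requirements

We now raise the multiplicities of some rings so that $G^*$ meets (3). Fix a line $\ell$. Let $\theta_j=(1+\epsilon)^j$, and for $j\ge0$ let
$$T_j=\{t:r_\ell(t)\ge\theta_j\}.$$
By (1), the relation $\lambda_G(t,t')\ge\theta_{j-1}$ is an equivalence relation on $T_j$. Call its classes the *$j$-classes*, and let $\nu_j$ be their number.

The next lemma pays for all magnitudes of requirements at once. Its use of the Gomory–Hu tree follows the $k$-cut analysis of Saran and Vazirani [19].

**Lemma 4.3.** $\sum_j\theta_j\nu_j\le(1+1/\epsilon)^2M_\ell$.

*Proof.* Each $(j+1)$-class lies in a $j$-class. Call a $j$-class $K$ *final* if it avoids $T_{j+1}$, and write $\theta_K=\theta_j$. Every $i$-class contains a final class of index at least $i$. Summing a geometric series gives
$$\sum_j\theta_j\nu_j\le(1+1/\epsilon)\sum_{K\text{ final}}\theta_K.$$

For each final $K$, choose $u_K\in K$ and a terminal $v_K$ on the other side of $\ell$ with $r(u_K,v_K)\ge\theta_K$.

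Let $K\ne K'$ be final, where $K$ is a $j$-class and $\theta_K\le\theta_{K'}$. Then $u_{K'}$ lies in $T_j$ but not in $K$. Hence
$$\lambda_G(u_K,u_{K'})<\min\{\theta_K,\theta_{K'}\}/(1+\epsilon).\tag{12}$$

Take a Gomory–Hu tree of $G$, and process the final classes in nonincreasing order of $\theta_K$. For each $K$ after the first, the current component of $u_K$ contains exactly one earlier $u_{K'}$. Delete a lightest edge on the path between them. By (12), its weight is less than $\theta_K/(1+\epsilon)$. In the end the vertices are partitioned into components $V_K\ni u_K$.

We claim that $v_K\in V_K$. Otherwise some deleted edge $e$ lies on the tree path from $u_K$ to $v_K$, all of whose edges weigh at least $\theta_K$. The edge $e$ is also a lightest edge on a tree path that ends at some $u_{K'}$ with $K'\ne K$. Together the two paths give $\lambda_G(u_K,u_{K'})\ge\theta_K$, contradicting (12).

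Every edge of $G$ between different components crosses the cut of a deleted tree edge. Therefore
$$\sum_Kd_G(V_K)\le\frac{2}{1+\epsilon}\sum_K\theta_K.$$

Let $S$ be the set of vertices on one side of $\ell$. Let $e_K$ be the number of edges of $G$ inside $V_K$ that cross $\ell$. Both $V_K\cap S$ and $V_K\setminus S$ separate $u_K$ from $v_K$, so
$$2\theta_K\le d_G(V_K\cap S)+d_G(V_K\setminus S)=d_G(V_K)+2e_K.$$
Sum over $K$ and use $\sum_Ke_K\le M_\ell$. This gives $\sum_K\theta_K\le(1+1/\epsilon)M_\ell$. ∎

Fix the component of the shift parallel to $\ell$. The *$i$-cells* of $\ell$ are the cells that the adjacent squares of side $2^i$ would have if $\ell$ bounded such squares. They do not depend on the other component of the shift.

For each $j$, start from the partition of $T_j$ into $j$-classes and run the following process.

> For $i=1,\dots,\log L-1$: while some $i$-cell $C$ contains terminals $t,t'\in T_j$ from different parts, unite these parts and record the *join* $(t,t',C)$ at stage $i$.

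At most $\nu_j$ joins are recorded for index $j$.

A join at stage $i$ is *executed* if $\ell$ does bound squares of side $2^i$. To execute it, consider the non-leaf squares inside $C$, including $C$ itself, that contain $t$ or $t'$. Raise the multiplicity of each of their rings to at least
$$m_j=\min\{R,\lfloor\theta_{j+1}\rfloor\}.$$
A terminal is joined by $R$ edges to the corner portal of its leaf. Each ring is connected in the same way to the corner portals of its square and of the children. So after the execution, $\lambda_{G^*}(t,t')\ge m_j$.

#### $G^*$ meets the strengthened requirements

The original requirements hold by (7) and Lemma 4.2. Now let $t,t'$ lie in a common cell of a square of side $2^i$ bounded by $\ell$. Suppose the value $k$ of (3) is positive, and choose $j$ with $\theta_j\le k<\theta_{j+1}$. Then $k\le m_j$, and $t,t'$ are in the same part of $T_j$ after stage $i$.

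All joins up to that stage are executed. Moreover, two members of the same $j$-class have connectivity at least $m_j$ in $G^*$, by (7) and Lemma 4.2. So (1) gives $\lambda_{G^*}(t,t')\ge k$. Thus $G^*$ meets $\bar r$.

#### The increase in length is small

The cell of a join contains two terminals, so it has side $2^i/B$. The join therefore costs at most $16\,\theta_{j+1}2^i/B$. By (2), it is executed with probability $2^{-i}$. By Lemma 4.3, the expected cost for $\ell$ is at most
$$\frac{16}{B}\sum_j\theta_{j+1}\nu_j=O\Big(\frac{M_\ell}{\epsilon^2B}\Big)=O(\epsilon)M_\ell.\tag{13}$$

### 4.3 The summaries

For a side $J$ of a non-root square $Q$, let $s(J)$ be the sum of $m(I)$ over its slots, minus the largest term. Put
$$\Lambda(Q)=2\sum_{J\text{ a side of }Q}s(J),\qquad\mu(Q)=\lfloor\Lambda(Q)/(P\log P)\rfloor.$$
Since $\Lambda(Q)\le8PR$ and $P\ge4$, we have $\mu(Q)\le4R$. Put $\mu=0$ at the root.

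By (10), Lemma 3.1 applies with this $\Lambda(Q)$ to both $G^*_Q$ and $G^*-G^*_Q$. The exceptional portals are the corner portal and the portal of a heaviest slot on each side.

#### The labeling

Give $Q$ the portal set $Z(Q)$. Let $f$ and $f^w$ be the summaries that Lemma 3.1 gives for $G^*_Q$, and let $g$ be the summary that it gives for $G^*-G^*_Q$.

The local network $F$ has two parts.

- The part $F_0$ covers the edges of $G^*$ that belong to $Q$. For a leaf it is the segment with its multiplicity, or $R$ copies of the star. For a non-leaf it consists of the ring and the links, with link multiplicities rounded up to powers of two.
- The second part consists of $\mu(Q)$ further copies of $\partial Q$, and $\mu(Q_j)$ copies of $\partial Q_j$ for each child.

No boundary is bought more than $5R$ times, so this is a valid local network.

#### The labeling is consistent

Fix a set $X$ of points and a non-leaf $Q$. Assign the vertices of its frame, and the portals of $Q$ and its children, to the two sides of a cut according to whether their locations lie in $X$. Edges of length zero are not cut. So at most $d_{F_0}(X)$ edges of the frame are cut.

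We extend this assignment optimally into the graphs of the children and, where needed, into $G^*-G^*_Q$. Each extension costs the value of a true cut function, which is at most the corresponding summary.

- *Inside and representative conditions.* Extend into the four children. For $f^w$, keep $w$ on the side given by $X$. This shows that the true cut function of $G^*_Q$ is at most the right side of the condition, with $F_0$ in place of $F$. The summary exceeds the true function by at most $\mu(Q)\operatorname{cyc}(X)$. The $\mu(Q)$ further copies of $\partial Q$ contribute at least this much to $d_F(X)$.
- *Outside condition.* Extend into $G^*-G^*_Q$ and the three children other than $Q_j$. This bounds the true cut function of $G^*-G^*_{Q_j}$ in the same way. The copies of $\partial Q_j$ cover the rounding.
- *Demand condition.* Extend everywhere, keeping $w$ and $w'$ on the sides given by $X$. The result is a cut of $G^*$ that separates them. Its value is at least $\bar r(w,w')$.

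For a leaf, the first argument applies with the leaf's edges in place of the frame.

#### The increase in length is small

We claim that $s(J)$ is at most the sum of $\omega(I)$ over the dyadic intervals $I\subseteq J$ that are longer than a slot. To see this, build $J$ from its slots by uniting halves. When two halves are united into $I$, the quantity "sum minus largest term" increases by the smaller of their two largest terms. This increase is at most $\omega(I)$.

A given interval $I$ appears in this bound for at most $\log P$ lengths of $J$. So by Lemma 4.1, on each line $\ell$,
$$\sum_i\sum_{|J|=2^i}s(J)\le(2+\log R)M_\ell\log P.$$

For a square $Q$ of side $2^i$, the second parts of the local networks contain $2\mu(Q)$ copies of $\partial Q$. These cost $8\mu(Q)2^i$. Charge this cost to the sides of $Q$ in proportion to $s(J)$. By (2), the expected charge to $\ell$ is
$$O\Big(\frac{1}{P\log P}\Big)\sum_i\sum_{|J|=2^i}s(J)=O\Big(\frac{\log2R}{P}\Big)M_\ell=O(\epsilon)M_\ell.\tag{14}$$

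Finally, add the length of the non-busy leaves, the bound (9), twice (11), and the bounds (13) and (14), summing over lines with (8). The labeling has expected length at most
$$\operatorname{length}(G')+O(\epsilon)\mathrm{OPT}=(1+O(\epsilon))\mathrm{OPT}.$$
This proves Theorem 3.2. ∎

### 4.4 Proof of Theorem 1.1

By Theorem 3.2, some shift has a labeling of length $(1+O(\epsilon))\mathrm{OPT}$. By Theorem 3.3, the dynamic program finds a feasible network for the rounded instance that is no longer. Reattaching the original terminals and uniting the groups of Section 2.2 preserves the ratio $1+O(\epsilon)$. We then rescale $\epsilon$.

Suppose $R\le n$. Then $L=n^{O(1)}$ and $P=O(\log2R)$. Both $\log A$ and $\log P$ are $O(\log\log n)$, and $B$ is a constant. So (4) is
$$n^{O(1)}(2R)^{O((\log\log n)^4)}.$$
If $R>n$, we first apply Lemma 2.2. The same estimates then hold with $\log R=O(\log n)$, and (4) is $n^{O((\log\log n)^4)}$. ∎

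## 5 Conclusion

We have shown that the Steiner network problem in the Euclidean plane can be approximated to any fixed accuracy, with no restriction on the size or form of the requirements. The scheme is polynomial for requirements up to $n^{1/(\log\log n)^4}$ and almost polynomial beyond that.

Whether there is a PTAS for all requirements remains open. The main obstacle in our approach is the factor $\log^4P$ in Lemma 3.1, since a PTAS can afford only a constant number of bits per portal. That lemma also depends on planarity, so higher dimensions would need a different way to summarize cuts.
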